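\documentclass[12pt]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsthm,amsmath,mathrsfs}
\usepackage{fullpage}
\usepackage{hyperref}

\numberwithin{equation}{subsection}

\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{ques}[equation]{Question}
\newtheorem*{thma*}{Theorem A}
\newtheorem*{thmb*}{Theorem B}

\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}

\theoremstyle{remark}
\newtheorem{exm}[equation]{Example}
\newtheorem{rmk}[equation]{Remark}

\renewcommand{\labelenumi}{\textup{(\alph{enumi})}}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Isom}{Isom}

\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Qbar}{\overline{\mathbb Q}}
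\newcommand{\calS}{\mathcal{S}}
\newcommand{\scrO}{\mathscr{O}}
\newcommand{\frakm}{\mathfrak{m}}
\newcommand{\bfm}{\mathbf{m}}
\newcommand{\bff}{\mathbf{f}}
\newcommand{\Belyi}{Bely\u{\i}}
\newcommand{\defi}{\textsf}

\begin{document}

\title{On the size of Galois orbits of plane trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  We show that almost every plane tree, viewed as a dessin d'enfant, has a
  Galois orbit of at least stretched exponential size: for every
  $\theta<4/27$, all but a vanishing proportion of the trees with $d$ edges
  have a field of moduli of degree at least $\exp(d^{\theta})$. In fact a
  single prime a little below $d^{2/3}$ already has a ramification index this
  large. The proof cuts a Shabat polynomial into $p$-adic discs and counts the
  wild discs by completing them to other polynomials, so that their stable
  reduction never has to be described.
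\end{abstract}

\keywords{Dessins d'enfants; field of moduli; Galois orbits; plane trees;
\Belyi\ maps; bad reduction}

\maketitle

\setcounter{tocdepth}{2}
{\small\tableofcontents}

The group $\Gal(\Qbar\,|\,\Q)$ permutes the dessins d'enfants of each degree,
and the program of Grothendieck \cite{Grothendieck} asks what its orbits are.
The most basic invariant of an orbit is its size, which is the degree of the
field of moduli. Plane trees, the dessins whose \Belyi\ map is a polynomial,
are the traditional testing ground. The action on them is faithful, by an
argument of Lenstra \cite{Schneps}. Moreover, every tree is defined over its
field of moduli \cite{Couveignes}; this is also a case of the descent theorem
for marked \Belyi\ maps, stated by Birch \cite{Birch} and proved by
D\`ebes--Emsalem \cite{DebesEmsalem} and Sijsling--Voight \cite{SV}. What
descent leaves open is how large this field is.

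Upper bounds come from combinatorics. An orbit is contained in a passport, and
this is how Sijsling--Voight \cite{SV} bound the degree of a field of
definition. Tables in small degree \cite{MSSV} suggest that the bound is often
attained. There are $4^{d+o(d)}$ trees with $d$ edges but only
$\exp(O(\sqrt d))$ lists of vertex degrees, so one expects a typical orbit to
be exponentially large.

Lower bounds require arithmetic input, and far less is known about them.
Pakovich \cite{Pakovich} obtained bounds for certain classes of trees from
torsion on elliptic curves. Zapponi \cite{ZapponiPrime} treated trees with a
prime number of edges by studying ramification at that prime, and Kochetkov
\cite{Kochetkov} extended this to some passports of composite degree; their
bounds are polynomial in $d$. Zapponi \cite{ZapponiFour} also studied in
detail the action of decomposition groups on trees of diameter four. For
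general \Belyi\ maps, the ramification of a prime $p$ in the field of moduli
has been analyzed by Beckmann \cite{Beckmann}, Raynaud \cite{Raynaud}, Wewers
\cite{Wewers}, and Obus \cite{Obus} when a Sylow $p$-subgroup of the monodromy
group is cyclic. To our knowledge, no superpolynomial lower bound has been
obtained for a typical tree. Our main result (Corollary \ref{cor:orbits})
provides one.

\begin{thma*}
  Let $0<\theta<4/27$. As $d\to\infty$, the proportion of plane trees with $d$
  edges whose Galois orbit has at least $\exp(d^{\theta})$ elements tends to
  $1$.
\end{thma*}

In particular, almost no tree with $d$ edges has a model over a number field of
degree less than $\exp(d^{1/7})$. No condition is imposed on $d$, and the
exceptional proportion is bounded by a negative power of $d$. The theorem is a
consequence of the following local statement (Theorem \ref{thm:main}).

\begin{thmb*}
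  Let $\theta>0$ and $\max\{1/2,(2+9\theta)/5\}<\alpha<2/3$. For all but a
  vanishing proportion of the primes $p\in[d^\alpha,2d^\alpha]$, and for every
  place of $\Qbar$ above $p$, almost every plane tree with $d$ edges has a
  field of moduli with ramification index at least $\exp(d^{\theta})$ at this
  place.
\end{thmb*}

For these primes the Sylow $p$-subgroups of $S_d$ have rank about $d/p$, so the
results on cyclic Sylow subgroups do not apply. We use only one component of
the reduction of the polynomial, the one nearest to infinity. Its residue
classes cut the tree into \emph{discs}. A disc of degree prime to $p$ is the
same thing as a smaller tree, which we call a \emph{child}, and each prime that
occurs as the degree of a child other than a star contributes to the
ramification. It therefore suffices to show that a typical tree has children of
many different prime degrees.

The difficulty lies in the discs of degree divisible by $p$, whose internal
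structure we do not know. We count them without looking inside. Each can be
completed to a polynomial in a great many ways, while the total number of
polynomials is known from topology. The resulting bound is accurate enough to
show that the trees with few children, or with children of few different
degrees, are a small minority. The method does not reach the expected
exponential lower bound, and we prove nothing about dessins other than trees.

Section \ref{sec:prelim} fixes notation and contains the precise statements. In
section \ref{sec:patch} we decompose a polynomial into discs, and in section
\ref{sec:ram} we relate its children to ramification. The wild discs are
counted in section \ref{sec:wild}. These counts are combined in section
\ref{sec:typical} to prove the main theorem.

\section{Preliminaries and precise statements}\label{sec:prelim}

We begin by recalling the dictionary between trees and polynomials, together
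with the few counting formulas that we need.

\subsection{Trees and polynomials}

Our \defi{plane trees} have their vertices colored alternately black and white,
and are taken up to isomorphisms preserving colors and orientation. The field
of moduli of a tree $T$ is written $\Q(T)$, so that the Galois orbit of $T$ has
$[\Q(T):\Q]$ elements.

A polynomial is \defi{normalized} if it is monic and its roots sum to zero. Let
$\calS_d$ be the set of normalized polynomials of degree $d$ over $\Qbar$ whose
critical values lie in $\{0,1\}$ (the normalized \defi{Shabat polynomials}).
This set does not grow when $\Qbar$ is enlarged. The tree of $P\in\calS_d$ is
$P^{-1}([0,1])$, with black vertices $P^{-1}(0)$ and white vertices
$P^{-1}(1)$. By the Riemann existence theorem \cite[Chapters 1--2]{LZ}, every
tree with $d$ edges arises in this way, the polynomials with the same tree as
$P$ are the $P(\zeta x)$ with $\zeta^d=1$, and $\#\calS_d$ is the Catalan
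number $C_d$. The polynomials $x^d$ and $x^d+1$ are the \defi{stars}; any other
tree has at least two vertices of each color.

\subsection{Counting}

Put $c_m=4^{-m}C_m$. Then $c_m\asymp m^{-3/2}$ and $\sum_{m\geq1}c_m=1$.
Lagrange inversion gives
\begin{equation}
  \varphi(L,M):=\sum_{\substack{m_1+\dots+m_L=M\\ m_j\geq 1}}c_{m_1}\cdots c_{m_L}
  =\frac{L}{M}\binom{2M}{M-L}4^{-M},
\end{equation}
and hence, with absolute implied constants,
\begin{equation}\label{eq:forest}
  \varphi(L,M)\ll LM^{-3/2}\ \text{ always},\qquad
  \varphi(L,M)\gg LM^{-3/2}\ \text{ if } L^2\leq M .
\end{equation}
By \defi{B\'ezout's inequality} we mean the statement that a system of
polynomial equations has at most as many isolated solutions as the product of
their degrees \cite[Example 12.3.1]{Fulton}.

\subsection{Statements}

This article is concerned with the following problem.

\begin{ques}
  How large is the field of moduli of a typical plane tree with $d$ edges?
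\end{ques}

From now on we fix real numbers $\theta$ and $\alpha$ with
\begin{equation}\label{eq:range}
  \theta>0,\qquad \max\Bigl\{\frac12,\frac{2+9\theta}{5}\Bigr\}<\alpha<\frac23 .
\end{equation}
Such an $\alpha$ exists exactly when $\theta<4/27$. Implied constants may depend
on $\theta$ and $\alpha$.

\begin{defn}
  A prime $p$ is \defi{admissible} for $d$ if $d^\alpha\leq p\leq 2d^\alpha$
  and the distance from $d/p$ to the nearest integer is at least
  $(\log d)^{-2}$.
\end{defn}

\begin{lem}\label{lem:admissible}
  All but a proportion $O(1/\log d)$ of the primes in $[d^\alpha,2d^\alpha]$
  are admissible.
\end{lem}

\begin{proof}
  An inadmissible prime in this interval divides an integer within
  $2d^\alpha(\log d)^{-2}$ of $d$. Since $\alpha>1/2$, for large $d$ each such
  integer has at most one prime factor in the interval. The interval contains
  $\gg d^\alpha/\log d$ primes.
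\end{proof}

\begin{thm}\label{thm:main}
  Let $p$ be admissible for $d$, and fix a place of $\Qbar$ above $p$. Let
  $e(T)$ be the ramification index of $\Q(T)$ at this place. Then the
  proportion of plane trees $T$ with $d$ edges such that $e(T)<\exp(d^\theta)$
  is
  \begin{equation*}
    O\bigl(d^{\,1+9\theta/2-5\alpha/2}(\log d)^9\bigr).
  \end{equation*}
\end{thm}

The exponent of $d$ is negative by \eqref{eq:range}. The proof is completed in
section \ref{subsec:proof}; we record two consequences first.

\begin{cor}\label{cor:orbits}
  Let $0<\theta<4/27$ and $\epsilon>0$. The proportion of plane trees $T$ with
  $d$ edges such that $[\Q(T):\Q]<\exp(d^\theta)$ is
  $O_{\theta,\epsilon}(d^{-2/3+9\theta/2+\epsilon})$.
\end{cor}

\begin{proof}
  Take $\alpha$ close to $2/3$, choose $p$ by Lemma \ref{lem:admissible}, and
  use $e(T)\leq[\Q(T):\Q]$.
\end{proof}

By Beckmann's theorem \cite{Beckmann}, no prime larger than $d$ ramifies in
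$\Q(T)$. In the opposite direction we obtain the following.

\begin{cor}
  Let $1/2<\alpha<2/3$. For almost all plane trees $T$ with $d$ edges, almost
  all primes in $[d^\alpha,2d^\alpha]$ ramify in $\Q(T)$.
\end{cor}

\begin{proof}
  Take $\theta$ small and average Theorem \ref{thm:main} over the admissible
  primes.
\end{proof}

\begin{rmk}
  The usual output of an algorithm for computing \Belyi\ maps is a list of
  coefficients, each written in a basis of a number field. By Corollary
  \ref{cor:orbits}, no such algorithm runs in time polynomial in $d$, even if
  it is only required to succeed on a positive proportion of trees.
\end{rmk}

\section{Patching}\label{sec:patch}

In this section and the next two, $p\geq5$ is an arbitrary prime. Let $K_0$ be
the completion of the maximal unramified extension of $\Q_p$, and let
$K\supset\Qbar$ be an algebraic closure of $K_0$. We write $v$ for its
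valuation with $v(p)=1$, and $\scrO$, $\frakm$, $k$ for the valuation ring,
maximal ideal, and residue field. A bar denotes reduction. We fix a
homomorphism $t\mapsto p^t$ from $\Q$ to $K^\times$ with $p^1=p$. The letter
$R$ stands for the ring of integers of a finite extension of $K_0$, enlarged as
needed.

\subsection{Germs}

A \defi{germ} is a series $g\in k[[y]]$ with $g(0)=0$ and $g'\neq0$, and its
\defi{degree} is its order of vanishing. It is \defi{tame} if its degree is
prime to $p$, and \defi{wild} otherwise. A wild germ of degree $\mu$ has
\defi{conductor} $h\geq1$ if its first monomial with exponent prime to $p$ is
$y^{\mu+h}$; equivalently, $g'/g$ vanishes to order $h-1$. We write
$\Isom(g,g_0)$ for the finite set of $\beta\in y\,k[[y]]^\times$ with
$g=g_0\circ\beta$. A tame germ of degree $m$ is isomorphic to $y^m$.

\begin{lem}\label{lem:jets}
  Let $g_0$ be a wild germ of degree $\mu$ and conductor $h$, and put
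  $n=\lfloor h/(p-1)\rfloor+1$.
  \begin{enumerate}
    \item For any germ $g$, truncation identifies $\Isom(g,g_0)$ with the set
      of $\beta=\beta_1y+\dots+\beta_ny^n$ such that $\beta_1\neq0$ and
      $g\equiv g_0\circ\beta \pmod{y^{\mu+h+n}}$.
    \item Suppose that $h<p-1$, that $g_0=A_0y^\mu(1+b_0y^h+\cdots)$, and that
      $g=Ay^\mu(1+by^h+\cdots)$ with $Ab\neq0$. Then $\Isom(g,g_0)$ is the set
      of solutions of
      \begin{equation*}
        A=A_0\beta_1^\mu,\qquad b=b_0\beta_1^h .
      \end{equation*}
      With $\gamma=\gcd(\mu,h)$, there are $\gamma$ solutions if
      $(A/A_0)^{h/\gamma}=(b/b_0)^{\mu/\gamma}$, and none otherwise.
  \end{enumerate}
\end{lem}

\begin{proof}
  Write $g_0=q^p+g_1$, where $q$ has order $\mu/p$ and $g_1$ has order $\mu+h$.
  Add to $\beta$ a series with leading term $cy^{j+1}$, where $j\geq n$. Then
  $q(\beta)^p$ changes in order at least $\mu+pj>\mu+h+j$. The change in
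  $g_1(\beta)$ has leading term $c'cy^{\mu+h+j}$, where $c'\neq0$ does not
  depend on $c$. So the congruence in (a) depends only on the truncation of
  $\beta$, and the remaining coefficients of $\beta$ can be solved for
  successively and uniquely. Part (b) is the case $n=1$.
\end{proof}

\subsection{Discs}

\begin{defn}
  Let $t\in\Q_{>0}$. A \defi{disc of level $t$} is a series $f\in R[[y]]$ such
  that $\overline f$ is a germ and the critical values of $f$ on $\frakm$ lie
  in $\{0,p^t\}$. An \defi{isomorphism} between discs $f$ and $f_0$ of the same
  level is a series $\beta\in R[[y]]$ with $\overline\beta\in y\,k[[y]]^\times$
  and $f=f_0\circ\beta$. It is \defi{strict} if $\overline\beta=y$.
\end{defn}

We apply the terminology for germs to a disc through its reduction. An
isomorphism induces an isometric bijection of $\frakm$. A strict automorphism
is the identity, by induction modulo the powers of the maximal ideal of $R$,
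since $\overline f{}'\neq0$. Thus $\Aut(f)$ embeds in $\Aut(\overline f)$.

The next lemma is the local-global principle for deformations of covers (see
Bertin--M\'ezard \cite{BertinMezard} and Sa\"{\i}di \cite{Saidi}), which has a
short proof for polynomials.

\begin{lem}\label{lem:patch}
  Let $G\in k[x]$ be normalized of degree $d$ prime to $p$, and let
  $\Sigma\subset k$ be a finite set containing the roots of $G'$. Let $A$ be a
  complete noetherian local ring with residue field $k$. For $a\in\Sigma$, let
  $f_a\in A[[y]]$ be a lift of $G(a+y)$. Then there are a unique normalized
  lift $F\in A[x]$ of $G$ and unique lifts $\beta_a\in A[[y]]$ of $a+y$ such
  that $F\circ\beta_a=f_a$ for all $a\in\Sigma$.
\end{lem}

\begin{proof}
  Solve successively modulo the powers of the maximal ideal of $A$. At each
  step the linearized problem is governed by the map
  \begin{equation*}
    k[x]_{\leq d-2}\oplus k[[y]]^\Sigma\to k[[y]]^\Sigma,\qquad
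    (\dot F,(\dot\beta_a)_a)\mapsto\bigl(\dot F(a+y)+G'(a+y)\dot\beta_a\bigr)_a .
  \end{equation*}
  Since $\deg G'=d-1$, this map is bijective by the Chinese remainder theorem.
\end{proof}

\subsection{Tops and children}

Suppose that $p\nmid d$. The \defi{level} of $P\in\calS_d$ is the least
$t=t(P)\geq0$ such that
\begin{equation}\label{eq:F}
  F(x)=p^tP(p^{-t/d}x)
\end{equation}
lies in $\scrO[x]$. We say that $P$ has \defi{good reduction} if $t(P)=0$. The
polynomial $F$ is normalized, with critical values in $\{0,p^t\}$. If $t>0$,
then some root of $F$ is a unit, and $\overline F$ is a top in the following
sense.

\begin{defn}
  A \defi{top} of degree $d$ is a normalized polynomial $G\in k[x]$ of degree
  $d$, different from $x^d$, such that every root of $G'$ is a root of $G$.
\end{defn}

We always write a top in the form
\begin{equation}\label{eq:top}
  G=\prod_{j=1}^L(x-x_j)^{m_j}\prod_{i=1}^s(x-a_i)^{\mu_i},
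  \qquad p\nmid m_j,\quad p\mid\mu_i,
\end{equation}
with distinct $x_j,a_i$, and we let $h_i$ be the conductor of the germ at
$a_i$. The function $G'/G$ has simple poles at the $x_j$ and can vanish only at
the $a_i$. Hence
\begin{equation}\label{eq:dlog}
  \sum_{j}\frac{m_j}{x-x_j}=d\,\frac{\prod_i(x-a_i)^{h_i-1}}{\prod_j(x-x_j)},
  \qquad L-1=\sum_i(h_i-1).
\end{equation}
If $s=0$, then $L=1$ and $G=x^d$, which is excluded. So every top has a wild
root, and \emph{every element of $\calS_m$ with $m<p$ has good reduction}.

\begin{prop}\label{prop:decomp}
  Let $p\nmid d$ and $t>0$.
  \begin{enumerate}
    \item Giving $P\in\calS_d$ of level $t$ is equivalent to giving a top $G$
      of degree $d$ and, for each root $a$ of $G$, a strict isomorphism class
      of discs of level $t$ lifting $G(a+y)$.
    \item The strict classes of discs of level $t$ lifting a given tame germ of
      degree $m$ correspond bijectively to the $Q\in\calS_m$ with $t(Q)<t$. The
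      disc corresponding to $Q$ is isomorphic to $p^tQ(p^{-t/m}y)$.
    \item The number of strict classes that lift a given germ $g$ and are
      isomorphic to a given disc $f$ is $\#\Isom(g,\overline f)/\#\Aut(f)$.
  \end{enumerate}
\end{prop}

\begin{proof}
  For (a), attach to $P$ the top $\overline F$ and the expansions of $F$ around
  lifts of its roots. Lemma \ref{lem:patch} provides the inverse: the critical
  points of the patched polynomial reduce to roots of $G$, so its critical
  values lie in $\{0,p^t\}$. For (b), choose an isomorphism of the germ with
  $y^m$ and apply Lemma \ref{lem:patch} to $x^m$. The polynomial
  $p^tQ(p^{-t/m}x)$ reduces to $x^m$ exactly when $t(Q)<t$. For (c), an element
  of $\Isom(g,\overline f)$ with lift $\beta$ gives the strict class of
  $f\circ\beta$, and two elements give the same class exactly when they differ
  by an element of $\Aut(f)$.
\end{proof}

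We call the polynomials $Q_j\in\calS_{m_j}$ attached to the tame roots the
\defi{children} of $P$. Their trees do not depend on the choices made in (b).

\begin{exm}
  The tree with two black vertices, of degrees $p$ and $1$, is given by
  $cx^p(x-1)$ with $c=-(p+1)^{p+1}/p^p$. Its level is $p$, and its top is
  $x^p(x-1)$ up to scaling and translation. So it has one wild disc, of degree
  $p$ and conductor $1$, and one child, which is a single edge.
\end{exm}

Let $\bfm=(m_1,\dots,m_L)$ be a tuple of positive integers prime to $p$, and
let $\bff=(f_1,\dots,f_s)$ be a tuple of wild discs of level $t$ and degrees
$\mu_i$, with $\sum m_j+\sum\mu_i=d$. Define $V(\bfm,\bff)$ to be the number of
tuples $((x_j),(a_i),(\beta_i))$ such that \eqref{eq:top} is a top and
$\beta_i\in\Isom(G(a_i+y),\overline f_i)$. By Proposition \ref{prop:decomp},
the number of $P\in\calS_d$ of level $t$ with $L$ children and $s$ wild discs
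is
\begin{equation}\label{eq:master}
  \frac{1}{L!\,s!}\sum_{\bfm,\bff}\frac{V(\bfm,\bff)}{\prod_i\#\Aut(f_i)}
  \prod_{j=1}^L\#\{Q\in\calS_{m_j}:t(Q)<t\},
\end{equation}
where the $f_i$ run over isomorphism classes. The same formula applies when
symmetric conditions are imposed on the discs and on the trees of the children.

\section{Ramification}\label{sec:ram}

We now explain why children of many different degrees force a large
ramification index. Throughout, $p\nmid d$, the polynomial $P\in\calS_d$ has
level $t>0$, and $F$ is as in \eqref{eq:F}.

\subsection{A bound on the level}

\begin{lem}\label{lem:level}
  We have $t\leq d\log_pd$.
\end{lem}

\begin{proof}
  We follow the different of $F$ along a decreasing family of balls, in the
  manner of Cohen--Temkin--Trushin \cite{CTT}. For $b\in\scrO$ and $\rho\geq0$,
  write $F(b+y)=\sum F_iy^i$ and put $v_{b,\rho}(F)=\min_i(v(F_i)+i\rho)$. This
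  depends only on the closed ball $v(x-b)\geq\rho$. Its right derivative in
  $\rho$ is the number of roots of $F$ in the open ball $v(x-b)>\rho$, counted
  with multiplicity. Put
  \begin{equation*}
    \delta=v_{b,\rho}(F')+\rho-v_{b,\rho}(F).
  \end{equation*}
  If the closed ball contains a root of $F$, then the minimum above is attained
  at some $i\geq1$, and so $\delta\leq v(i)\leq\log_pd$.

  Call an open ball \emph{heavy} if it contains a root of $F$, and at least as
  many roots of $F'$ as of $F$. The residue class of a wild root of
  $\overline F$ is heavy, and it has $\rho=v_{b,\rho}(F)=\delta=0$. A heavy ball
  contains at least two distinct roots of $FF'$. Shrink it to the smallest
  closed ball containing all its roots of $FF'$. Along the way $v_{b,\rho}(F)$
  grows with slope at most $d$, and $\delta$ with slope at least $1$.

  Suppose that $v_{b,\rho}(F)<t$ on this closed ball. On a maximal open subball
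  without roots of $F$, the valuation of $F$ is constantly $v_{b,\rho}(F)$, so
  such a subball contains no critical point. One of the other maximal open
  subballs is therefore heavy, and we repeat the process with it. The number of
  distinct roots of $FF'$ drops at each step. So we end at a ball with
  $t\leq v_{b,\rho}(F)\leq d\delta\leq d\log_pd$.
\end{proof}

\subsection{Children and inertia}

\begin{prop}\label{prop:ram}
  Let $T$ be the tree of $P$. Let $\mathcal L$ be the set of primes $\ell<p$
  such that $P$ has a child of degree $\ell$ that is not a star. Then
  \begin{equation*}
    e(T)\geq\frac{1}{d^3\log_pd}\prod_{\ell\in\mathcal L}\ell .
  \end{equation*}
\end{prop}

\begin{proof}
  Choose a root $z$ of $P$ with $v(z)=-t/d$. Let $E$ be the number field
  generated by $z$ and the coefficients of $P$, and let $e$ be its ramification
  index. At most $d$ elements of $\calS_d$ have tree $T$, so
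  $[E:\Q(T)]\leq d^2$ and $e\leq d^2e(T)$. Note that $et$ is a positive
  integer.

  Let $Q$ be a child of degree $\ell\in\mathcal L$ that is not a star, with
  $n_0$ black and $n_1$ white vertices. Since $n_0+n_1=\ell+1$ and
  $n_0,n_1\geq2$, we have $\ell\nmid n_0n_1$. As $Q$ has good reduction, its
  vertices are integral. The difference between a white vertex $\xi'$ and a
  black vertex $\xi$ divides $Q(\xi')-Q(\xi)=1$, so it is a unit.

  The polynomial $P(zx)/z^d\in E[x]$ differs from $F$ by a unit rescaling. By
  Proposition \ref{prop:decomp}(b), the residue class belonging to $Q$ contains
  $n_0$ distinct roots $x'$ of $P(zx)$ and $n_1$ distinct roots $x''$ of
  $P(zx)-1$, and $v(x'-x'')=t/\ell$ for every such pair. The group
  $\Gal(K\,|\,EK_0)$ acts trivially on $k$, so it preserves both sets of roots.
  Hence $\prod(x'-x'')$ lies in $EK_0$, and its valuation $n_0n_1t/\ell$ lies
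  in $\frac1e\Z$. Thus $\ell$ divides $et$. This holds for all
  $\ell\in\mathcal L$, and we conclude by Lemma \ref{lem:level}.
\end{proof}

\section{Counting wild discs}\label{sec:wild}

For $\mu$ a positive multiple of $p$ and $h\geq1$, put
\begin{equation*}
  w(\mu,h)=4^{-\mu}\sum_f\frac{1}{\#\Aut(f)},
\end{equation*}
where $f$ runs over the isomorphism classes of discs of degree $\mu$ and
conductor $h$, of all levels. In this section we prove an upper bound for small
$h$, a lower bound for $\mu=p$, and a cruder upper bound for large $h$. All
implied constants are absolute.

\subsection{Small conductor}

The following system is familiar from the study of trees of diameter four
\cite{ZapponiFour}. Call a tuple of integers \defi{nonresonant} if no nonempty
subsum is divisible by $p$.

\begin{lem}\label{lem:powersum}
  Let $1\leq h<p$, let $(m_1,\dots,m_h)$ be nonresonant, and let
  $c\in k^\times$. Then the system
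  \begin{equation*}
    \sum_jm_jz_j^i=0\quad(1\leq i<h),\qquad \sum_jm_jz_j^h=c
  \end{equation*}
  has exactly $h!$ solutions in $k^h$. Each is simple and has distinct nonzero
  coordinates.
\end{lem}

\begin{proof}
  Suppose that the $z_j$ take exactly $\nu\geq1$ distinct nonzero values. After
  grouping equal values, a Vandermonde determinant shows that the first $\nu$
  sums cannot all vanish. So there are no solutions at infinity, and every
  solution has $\nu=h$. There the Jacobian determinant
  $h!\prod_j m_j\prod_{i<j}(z_j-z_i)$ is nonzero. Now apply B\'ezout's theorem.
\end{proof}

\begin{lem}\label{lem:onewild}
  Let $f$ be a wild disc of degree $\mu$ and conductor $h<p-1$, and let
  $\bfm=(m_1,\dots,m_h)$ be nonresonant with sum $M$. Then
  $V(\bfm,f)=(\mu+M)\,h!$.
\end{lem}

\begin{proof}
  Instead of requiring the roots to sum to zero, we may put the wild root at
  $0$. Set $z_j=1/x_j$, so that
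  $G'/G=-\sum_{i\geq1}\bigl(\sum_jm_jz_j^i\bigr)x^{i-1}$. The conductor at $0$
  is $h$ exactly when the first $h-1$ of these sums vanish and the next does
  not, and then $G'/G$ has no other finite zero. In the notation of Lemma
  \ref{lem:jets}(b), we have $A=\prod_j(-z_j)^{-m_j}$ and
  $b=-h^{-1}\sum_jm_jz_j^h$. Substitute $z=\beta_1z^\circ$. The conditions
  other than $A=A_0\beta_1^\mu$ become the system of Lemma \ref{lem:powersum}
  for $z^\circ$, with $c=-hb_0$. For each of its $h!$ solutions, the remaining
  condition prescribes a nonzero value for $\beta_1^{\mu+M}$.
\end{proof}

\begin{prop}\label{prop:small}
  If $H$ is a positive integer with $H^2<p$, then
  \begin{equation*}
    \sum_{h\leq H}h\,w(\mu,h)\ll H^3\mu^{-5/2}.
  \end{equation*}
\end{prop}

\begin{proof}
  Put $D=\mu+H^2$, and count the elements of $\calS_D$ with a single wild disc,
  of degree $\mu$ and conductor at most $H$. The degrees of the children sum to
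  $H^2<p$. So they are nonresonant, and the conditions $t(Q)<t$ in
  \eqref{eq:master} hold automatically. By Lemma \ref{lem:onewild},
  \begin{equation*}
    D\sum_{h\leq H}w(\mu,h)\varphi(h,H^2)\leq c_D .
  \end{equation*}
  The claim now follows from \eqref{eq:forest}.
\end{proof}

\subsection{Discs of prime degree}

In the discs that we construct next, the black and the white vertices gather in
two clusters, as Zapponi \cite{ZapponiPrime} found for trees with $p$ edges.

\begin{prop}\label{prop:simple}
  For $p$ large and $1\leq h\leq\sqrt p$, there are $\gg4^pp^{-5/2}$
  isomorphism classes of discs of degree $p$, conductor $h$, and level $p/h$.
  Their automorphism groups are trivial.
\end{prop}

\begin{proof}
  The last statement follows from Lemma \ref{lem:jets}(b). Put $\nu=p+1-h$.
  Choose $n_0,n_1\geq2$ with $n_0+n_1=\nu$, and compositions
  $p=a_1+\dots+a_{n_0}=b_1+\dots+b_{n_1}$. Let $\rho_0=p^{1/(n_0-1)}$ and
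  $\rho_1=p^{1/(n_1-1)}$. We look for points $x_i=\rho_0\xi_i$ and
  $y_j=1+\rho_1\zeta_j$ with $\xi_1=\zeta_1=0$, and a unit $\kappa$, such that
  \begin{equation}\label{eq:moments}
    \lambda(g):=\sum_ia_ig(x_i)-\sum_jb_jg(y_j)=p\kappa\cdot[x^{\nu-1}]g
  \end{equation}
  for all polynomials $g$ of degree less than $\nu$.

  These polynomials have the following basis in $\Z[x]$. For $0\leq l<n_0$, let
  $g_l$ be congruent to $x^l$ modulo $x^{n_0}$ and to $0$ modulo $(x-1)^{n_1}$.
  For $0\leq l<n_1$, let $g_l^*$ be congruent to $0$ modulo $x^{n_0}$ and to
  $(x-1)^l$ modulo $(x-1)^{n_1}$. By the residue theorem,
  \begin{equation*}
    \gamma_l:=[x^{\nu-1}]g_l=\pm\binom{\nu-2-l}{n_1-1},
  \end{equation*}
  which is a unit since $\nu\leq p$. Moreover
  $\lambda(g_l)\equiv\rho_0^l\sum_ia_i\xi_i^l$ modulo $p\frakm$, as polynomials
  in the $\xi_i$ and $\zeta_j$. Divide \eqref{eq:moments} for $g_0$ by $p$, and
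  for $g_l$ with $l\geq1$ by $\rho_0^l$. The resulting equations reduce to
  \begin{equation*}
    \kappa\gamma_0=1,\qquad \sum_{i\geq2}a_i\xi_i^l=0\quad(1\leq l<n_0-1),\qquad
    \sum_{i\geq2}a_i\xi_i^{n_0-1}=\kappa\gamma_{n_0-1}.
  \end{equation*}
  The $g_l^*$ with $l\geq1$ give a similar system for the $\zeta_j$. The
  equation for $g_0^*=1-g_0$ is redundant, because $\lambda(1)=0$. By Lemma
  \ref{lem:powersum} and Hensel's lemma we obtain $(n_0-1)!\,(n_1-1)!$
  solutions of \eqref{eq:moments}, with distinct reductions
  $(\overline\xi,\overline\zeta)$. In each of them the $\nu$ points are
  distinct.

  Given a solution, put $A=\prod(x-x_i)^{a_i}$, $B=\prod(x-y_j)^{b_j}$, and
  $S=A-B$. The logarithmic derivative of $A/B$ has simple poles at the $\nu$
  points and vanishes to order $\nu$ at infinity, so that
  \begin{equation*}
    \frac{A'}{A}-\frac{B'}{B}=\sum_{l\geq0}\lambda(x^l)x^{-l-1}
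    =\frac{p\kappa}{\prod(x-x_i)\prod(x-y_j)} .
  \end{equation*}
  Hence every $\lambda(x^l)$ is divisible by $p$. It follows that
  $A/B=1-\frac{p\kappa}{\nu-1}x^{1-\nu}+\cdots$, and that the coefficients of
  $x^{-1},\dots,x^{1-p}$ in this series are divisible by $p$. So $S=B(A/B-1)$
  has degree $h$, its leading coefficient has valuation $1$, and all its
  nonconstant coefficients are divisible by $p$. Its constant term $-B(0)$ is
  congruent to $1$. Therefore
  \begin{equation*}
    f(y)=p^{p/h}\,(A/S)(p^{-1/h}y)
  \end{equation*}
  lies in $R[[y]]$ and reduces to $y^p/(1+cy^h)$ with $c\neq0$. The finite
  critical points of $A/S$ are among the $x_i$ and $y_j$, where it takes the
  values $0$ and $1$. So $f$ is a disc of the required kind. It comes with a
  numbering of the roots of $f$ and of $f-p^{p/h}$ in $\frakm$.

  An isomorphism $\beta$ of discs multiplies the difference of any two points
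  of $\frakm$ by a unit congruent to $\beta'(0)$. Since
  $\xi_i=(x_i-x_1)/(\rho_0(y_1-x_1))$, the numbered disc determines
  $\overline\xi$, and likewise $\overline\zeta$. It also determines the two
  compositions. Forgetting the numbering, we find at least
  \begin{equation*}
    \sum_{\substack{n_0+n_1=\nu\\ n_0,n_1\geq2}}\frac{1}{n_0n_1}
    \binom{p-1}{n_0-1}\binom{p-1}{n_1-1}
    \geq\frac1{p^2}\left(\binom{2p-2}{p-1-h}-2^p\right)\gg4^pp^{-5/2}
  \end{equation*}
  isomorphism classes.
\end{proof}

\subsection{Large conductor}

For large $h$ the argument of Proposition \ref{prop:small} breaks down:
resonances cannot be avoided, and wild germs have moduli. We make room by
allowing the completed polynomial a few extra critical values. The polynomials
then move in families, and we compare the degrees of these families instead of
numbers of points.

\begin{prop}\label{prop:large}
  There is an absolute constant $C$ such that for $p$ large, $\mu<p^2$, and
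  $6\leq h<p^2$, we have
  \begin{equation*}
    w(\mu,h)\leq p^C\exp\bigl(Chp^{-1/3}\log p\bigr).
  \end{equation*}
\end{prop}

For the proof, put
\begin{equation*}
  B=\lfloor p^{2/3}\rfloor,\quad n=\Bigl\lfloor\frac{h}{p-1}\Bigr\rfloor+1,\quad
  N=h+n-1,\quad r=\Bigl\lceil\frac{4Bh}{p}\Bigr\rceil+2,\quad L=h+r .
\end{equation*}
Then $L\leq2h$ and $L+n-N=r+1$. Fix an integer $M\in[L,BL]$ prime to $p$, and
put $D=\mu+M$. Then $D\leq p^3$ and
\begin{equation}\label{eq:room}
  M/p\leq2Bh/p<r-(n-1)=L-N .
\end{equation}
Let $\PP$ be the projective space of polynomials in $y$ of degree at most $D$
that vanish at $0$. Let $Z\subset\PP_K$ be the closure of the set of those of
degree $D$ for which, for some $c\in K$, all but at most $r$ of the $D-1$
critical values (counted with multiplicity) lie in $\{0,c\}$.

\begin{lem}\label{lem:Z}
  The variety $Z$ has pure dimension $r+1$ and degree at most $D^{2r+1}4^D$.
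\end{lem}

\begin{proof}
  Work in the chart $\A^{D-1}$ of monic polynomials, and give the coefficient
  of $y^{D-i}$ weight $i$. The Lyashko--Looijenga map \cite[Chapter 5]{LZ}
  sends a polynomial to its multiset of critical values, which is a point of
  another $\A^{D-1}$. This map is weighted homogeneous and only $y^D$ lies over
  the origin, so it is finite, and hence flat.

  For $1\leq b\leq D-1-r$, pull it back along the finite map that sends
  $(c,v_1,\dots,v_r)\in\A^{r+1}$ to the multiset consisting of $v_1,\dots,v_r$,
  of $b$ copies of $c$, and of zeros. The reduced pullback $Z_b$ has pure
  dimension $r+1$, and in our chart $Z$ is the union of the images of the
  $Z_b$. Let $\delta_b$ be the number of points in a general fiber of
  $Z_b\to\A^{r+1}$. Since $c$ and the $v_i$ have weight $D$, the functions of
  weight at most $jD$ on $Z_b$ form a space of dimension
  $(\delta_b+o(1))j^{r+1}/(r+1)!$ as $j\to\infty$. This space contains the
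  polynomials of ordinary degree at most $j$ on $\A^{D-1}$. Comparing Hilbert
  functions gives $\deg Z\leq\sum_b\delta_b$.

  A point in a general fiber is a normalized polynomial with given critical
  values, together with one of its at most $D$ roots. By the Riemann existence
  theorem, the polynomial is determined by a factorization
  $\sigma_0\sigma_c\tau_1\cdots\tau_r$ of a fixed $D$-cycle, in which the
  $\tau_i$ are transpositions and the indices of the factors sum to $D-1$. In
  such a factorization $\sigma_0$ is determined by a noncrossing partition
  \cite{Biane}. So there are at most $C_DD^{2r}\leq4^DD^{2r}$ factorizations,
  for all $b$ together.
\end{proof}

Now let $f$ be a disc of degree $\mu$ and conductor $h$, and write
$\overline f=A_0y^\mu U(y)$ with $U(0)=1$. Let $\bfm\in\{1,\dots,B\}^L$ have sum
$M$, and let $\Aut(\bfm)\leq S_L$ be its stabilizer. Define
$Y=Y(f,\bfm)\subset\A^{L+n}_k$, with coordinates
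$z_1,\dots,z_L,\lambda_1,\dots,\lambda_n$, by
\begin{equation}\label{eq:Y}
  \prod_{j=1}^L(1-z_jy)^{m_j}\equiv W^\mu\,U(\lambda_1yW)\pmod{y^{N+1}},
  \qquad W=1+\sum_{i=1}^{n-1}(\lambda_{i+1}y)^i .
\end{equation}
Let $Y^\circ$ be the open subset on which the $z_j$ are distinct and nonzero
and $\lambda_1\neq0$. Define
\begin{equation*}
  \pi:Y\to\PP_k,\qquad \pi(z,\lambda)=y^\mu\prod_j(1-z_jy)^{m_j}.
\end{equation*}
By Lemma \ref{lem:jets}(a) with $\beta=\lambda_1yW$, every polynomial in
$\pi(Y^\circ)$ has a scalar multiple whose germ at $0$ is isomorphic to
$\overline f$.

\begin{lem}\label{lem:Y}
  The closure of $\pi(Y^\circ)$ has pure dimension $r+1$ and degree at least
  $N!/(N^n\,\#\Aut(\bfm))$.
\end{lem}

\begin{proof}
  The congruence \eqref{eq:Y} consists of $N$ homogeneous equations, of degrees
  $1,\dots,N$. So every component of $Y$ has dimension at least $r+1$. By
  logarithmic differentiation, the Jacobian matrix with respect to $z$ has the
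  same rank as $(m_jz_j^{i-1})_{i\leq N,\,j\leq L}$. This rank is $N$ when the
  $z_j$ are distinct. Hence $Y^\circ$ is smooth of dimension $r+1$, and the
  locus where the $z_j$ are distinct and $\lambda_1=0$ has dimension at most
  $r$.

  Next consider a stratum on which the $z_j$ take exactly $L'<L$ distinct
  nonzero values, according to a fixed pattern. Group equal factors on the left
  of \eqref{eq:Y}, and let $\nu\leq M/p$ be the number of resulting exponents
  divisible by $p$. The Jacobian matrix with respect to the $L'$ values has
  rank $\min(N,L'-\nu)$. So for fixed $\lambda$ the stratum has dimension at
  most $\max(L'-N,\nu)$, which is less than $L-N$ by \eqref{eq:room}. Its total
  dimension is therefore at most $r$. We conclude that $Y^\circ$ is dense in
  $Y$, and that $Y$ is a reduced complete intersection of degree $N!$.

  The map $\pi$ lands in the affine space of polynomials
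  $y^\mu(1+\cdots)$. It is homogeneous if the coefficient of $y^{\mu+i}$ is
  given weight $i$. Suppose that $\pi(z,\lambda)=y^\mu$. Then $z=0$. The
  coefficient of $y^{h-1}$ in the logarithmic derivative of \eqref{eq:Y} gives
  $\lambda_1=0$, so that $W^\mu\equiv1\pmod{y^{N+1}}$. Since $p^2\nmid\mu$ and
  $p(n-1)\leq N$, this forces $W=1$. Thus $\pi$ is a finite map to this affine
  space.

  A fiber of $\pi$ through a point of $Y^\circ$ has length at most
  $\kappa=N^n\,\#\Aut(\bfm)$. Indeed, there are $\#\Aut(\bfm)$ simple solutions
  for $z$. For each of them, $\lambda$ lies in a finite subscheme of $\A^n$ cut
  out by equations of degree at most $N$. So $k[Y]$ is a finite graded module
  over $k[\pi(Y)]$, of rank at most $\kappa$ on each component. As
  $j\to\infty$, the dimension of its part of degree at most $j$ is therefore at
  most $\kappa+o(1)$ times that of the part of $k[\pi(Y)]$ of weight at most
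  $j$. A monomial of weight at most $j$ has degree at most $j$, and so
  $N!\leq\kappa\deg\pi(Y)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:large}]
  Let $\mathcal F$ be a finite set of pairwise nonisomorphic discs of degree
  $\mu$ and conductor $h$. Let $Z_k$ be the special fiber of the closure of $Z$
  in $\PP_R$; it has dimension $r+1$. Choose a linear subspace
  $\Lambda\subset\PP_R$ of codimension $r+1$ with general reduction. Then
  $\Lambda_k\cap Z_k$ is finite, so that $\Lambda_K\cap Z$ is finite and has at
  most $\deg Z$ points. Moreover, for every $f\in\mathcal F$ and every $\bfm$,
  the number of points of $\Lambda_k\cap\pi(Y^\circ)$ is at least the bound in
  Lemma \ref{lem:Y}. We claim that each of these points lifts to
  $\prod_jC_{m_j}$ points of $\Lambda_K\cap Z$.

  Represent the point by a polynomial $G$ whose germ at $0$ is isomorphic to
  $\overline f$, and let $t$ be the level of $f$. Away from the roots of $G$,
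  the derivative $G'$ has
  \begin{equation*}
    (D-1)-(\mu+h-1)-(M-L)=r
  \end{equation*}
  zeros, counted with multiplicity; call them \emph{extra}. Lift the germ at
  $0$ to a disc that is isomorphic to $f$ and vanishes at $0$. Lift the germ at
  each $1/z_j$ to a disc of level $t$; since $m_j<p$, there are $C_{m_j}$
  strict classes to choose from. At an extra zero of multiplicity $\nu$, take
  any lift of the local expansion of $G$, and add a polynomial of degree less
  than $\nu$ with indeterminate coefficients. This uses $r$ indeterminates
  $u_1,\dots,u_r$ in all.

  Up to an affine change of variable, Lemma \ref{lem:patch} applies and gives a
  lift of $G$ over $R[[u_1,\dots,u_r]]$. Translate it so that the chosen root
  of the wild disc is at $0$, and then substitute $(1+u_0)y$ for $y$. We obtain
  a morphism
  \begin{equation*}
    \psi:\operatorname{Spec}R[[u_0,\dots,u_r]]\to\PP_R .
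  \end{equation*}
  Every specialization $u\in\frakm^{r+1}$ is mapped into $Z$, so $\psi$ factors
  through the closure of $Z$.

  On the special fiber, $\psi$ is injective on the tangent space. Indeed, let
  $\dot u$ be a tangent vector, and let $\dot F$ be the corresponding
  derivative of the polynomial. Modulo $G'$, this derivative is zero at the
  origin, and at the extra zeros its coefficients are
  $\dot u_1,\dots,\dot u_r$. Suppose that $\dot F$ is a scalar multiple of $G$.
  Since $h\geq2$, the order of $G'$ at $0$ exceeds that of $G$, so $\dot F=0$.
  Then $\dot u_1=\dots=\dot u_r=0$, whence $\dot F=\dot u_0yG'$ and
  $\dot u_0=0$.

  Because $\Lambda_k\cap Z_k$ is finite, it follows that the $r+1$ equations of
  $\Lambda$ cut out an artinian quotient of $k[[u_0,\dots,u_r]]$. They thus
  form a regular sequence, and the corresponding quotient of
  $R[[u_0,\dots,u_r]]$ is nonzero, finite, and flat over $R$. It has an
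  $\scrO$-point, which yields a point $F\in\Lambda_K\cap Z$.

  All our choices can be read off from $F$. Its reduction gives $G$ up to a
  scalar, and hence $\bfm$ up to order. A wild disc has more critical points
  than its roots account for, so $F$ has exactly one nonzero critical value on
  $\frakm$. There is a unique scaling of $F$ that is integral, has nonzero
  reduction, and makes this value of the form $p^t$. It determines the class of
  $f$ and the strict classes at the tame roots. This proves the claim, and
  shows that all the points obtained are distinct.

  Each multiset $\bfm$ has $L!/\#\Aut(\bfm)$ orderings, and
  $N^nL!/N!\leq D^{r+1}$. So Lemma \ref{lem:Z} gives
  \begin{equation*}
    4^{-\mu}\,\#\mathcal F\sum_{\substack{\bfm\in\{1,\dots,B\}^L\\ m_1+\dots+m_L=M}}
    c_{m_1}\cdots c_{m_L}\leq D^{3r+2}\leq p^{9r+6}.
  \end{equation*}
  Now sum over the at most $p^3$ values of $M$ prime to $p$. Given
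  $m_1,\dots,m_{L-1}$, at least one of the choices $m_L=1,2$ makes $M$ prime to
  $p$. The resulting sum over $\bfm$ is therefore at least
  \begin{equation*}
    c_2\Bigl(\sum_{m\leq B}c_m\Bigr)^{L-1}\geq c_2\exp\bigl(-O(hB^{-1/2})\bigr).
  \end{equation*}
  Since $r\ll1+hp^{-1/3}$ and $\mathcal F$ was arbitrary, the proposition
  follows.
\end{proof}

\section{Typical trees}\label{sec:typical}

In this final section, $d$ is large and $p$ is admissible for $d$. In
particular, $p\nmid d$ and $d<p^2$. We show in turn that a typical element of
$\calS_d$ has bad reduction, that it has many children, and that these have
many different prime degrees.

\subsection{Good reduction is rare}

\begin{prop}\label{prop:good}
  For every $A>0$, the proportion of elements of $\calS_d$ with good reduction
  is $O_A(d^{-A})$.
\end{prop}

\begin{proof}
  A polynomial with good reduction can serve as a child of many larger ones,
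  and we iterate this observation. Fix $J\geq1$, and put
  $M_0=\lfloor p/(2J\log^2d)\rfloor$. Choose intervals of integers
  $I_1>\dots>I_J$ inside $[\sqrt{M_0}/4,\sqrt{M_0}/2]$, each with
  $\gg_J\sqrt{M_0}$ elements. Put $t_0=0$ and $t_i=p/\min I_i$ for $i\geq1$.
  For $0\leq i\leq J$, let
  \begin{equation*}
    \mathcal N_i=[d+ip,\;d+ip+iM_0],\qquad
    \Sigma_i=\sum_{m\in\mathcal N_i}4^{-m}\,\#\{Q\in\calS_m:t(Q)\leq t_i\}.
  \end{equation*}
  By admissibility, no $\mathcal N_i$ contains a multiple of $p$.

  Let $i<J$ and $h\in I_{i+1}$, so that $t_i<p/h\leq t_{i+1}$. Combine a disc
  from Proposition \ref{prop:simple} with one child counted by $\Sigma_i$ and
  $h-1$ children of total degree at most $M_0$. The degrees of the children are
  nonresonant, and the resulting polynomials are counted by $\Sigma_{i+1}$. The
  large child can occupy any of the $h$ positions in $\bfm$. So
  \eqref{eq:master}, Lemma \ref{lem:onewild}, and \eqref{eq:forest} give
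  \begin{equation*}
    \Sigma_{i+1}\gg\Sigma_i\,d\,p^{-5/2}\sum_{h\in I_{i+1}}h\sum_{M\leq M_0}\varphi(h-1,M)
    \gg_J\Sigma_i\,\frac{d}{p^{3/2}\log^2d}.
  \end{equation*}
  On the other hand, $\Sigma_J\leq\sum_{m\in\mathcal N_J}c_m\leq p\,c_d$. The
  proportion in question is therefore
  \begin{equation*}
    \Sigma_0/c_d\ll_Jp\,\bigl(p^{3/2}d^{-1}\log^2d\bigr)^J .
  \end{equation*}
  Since $\alpha<2/3$, it suffices to take $J$ large.
\end{proof}

\subsection{Counting tops}

\begin{prop}\label{prop:tops}
  In \eqref{eq:master}, let $f_i$ have degree $\mu_i$ and conductor $h_i$, and
  put $n_i=\lfloor h_i/(p-1)\rfloor+1$. Then
  \begin{equation*}
    V(\bfm,\bff)\leq(L-1)!\prod_{i=1}^sU_i,\qquad\text{where}\quad
    U_i=\begin{cases}h_id+\mu_iL&\text{if }h_i<p-1,\\
    (2d)^{2n_i}&\text{otherwise.}\end{cases}
  \end{equation*}
\end{prop}

\begin{proof}
  We may assume that $L-1=\sum(h_i-1)$, since otherwise $V=0$. We write down
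  equations for the $x_j$ and $a_i$. Normalization is one linear equation.
  After clearing denominators, the identity \eqref{eq:dlog} amounts to $L-1$
  equations, of degrees $1,\dots,L-1$. It remains to prescribe the germ at each
  $a_i$.

  Suppose first that $h_i<p-1$. The germ is $Ay^{\mu_i}(1+by^{h_i}+\cdots)$,
  where $A$ is a polynomial of degree $d-\mu_i$ in the unknowns and, by
  \eqref{eq:dlog},
  \begin{equation*}
    b=\frac{d}{h_i}\,\frac{\prod_{l\neq i}(a_i-a_l)^{h_l-1}}{\prod_j(a_i-x_j)} .
  \end{equation*}
  Put $\gamma=\gcd(\mu_i,h_i)$. By Lemma \ref{lem:jets}(b), the germ is
  isomorphic to $\overline f_i$ exactly when one equation of degree at most
  $(h_id+\mu_iL)/\gamma$ holds, and then there are $\gamma$ choices for
  $\beta_i$.

  If $h_i\geq p-1$, take the first $n_i$ coefficients of $\beta_i$ as further
  unknowns and impose the congruence of Lemma \ref{lem:jets}(a). Below degree
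  $\mu_i+h_i$, both sides involve only the monomials $y^{\mu_i+lp}$ with
  $l\geq0$. So there are at most $\lceil h_i/p\rceil+n_i\leq2n_i$ new
  equations. As $\mu_i+h_i\leq d$, each has degree at most $2d$.

  On the open set where the $x_j$ and $a_i$ are distinct, the solutions are
  tops with the prescribed germs. There are finitely many of them, since by
  Proposition \ref{prop:decomp} each such top belongs to an element of
  $\calS_d$. So these solutions are isolated, and B\'ezout's inequality gives
  the result.
\end{proof}

For a set $S$ of primes, put $c_m^S=2\cdot4^{-m}$ if $m\in S$, and $c^S_m=c_m$
otherwise. Consider the elements of $\calS_d$ of positive level for which every
child with degree in $S$ is a star. We insert Proposition \ref{prop:tops} into
\eqref{eq:master}, sum over $t$, and drop all conditions on levels. This shows
that the proportion of such elements is at most
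\begin{equation}\label{eq:upper}
  \frac1{c_d}\sum_{s\geq1}\frac1{s!}\sum_{(\mu_i,h_i)_{i\leq s}}
  \Bigl(\prod_{i=1}^sw(\mu_i,h_i)U_i\Bigr)\frac1L
  \sum_{m_1+\dots+m_L=d-\sum\mu_i}c^S_{m_1}\cdots c^S_{m_L},
\end{equation}
where $L=1+\sum(h_i-1)$ and $\mu_i,h_i\leq d$. If the number of children is
restricted to some range, then $L$ can be restricted to the same range.

\subsection{Proof of the main theorem}\label{subsec:proof}

Put
\begin{equation*}
  X=3d^\theta,\qquad H=\lceil X^{3/2}\log^3d\rceil,\qquad
  \varepsilon=H^3dp^{-5/2}\asymp d^{\,1+9\theta/2-5\alpha/2}\log^9d .
\end{equation*}
By \eqref{eq:range}, we have $\varepsilon\to0$, and for large $d$ also
\begin{equation}\label{eq:sizes}
  2X<p,\qquad H^2<p,\qquad Hp\log^3d\leq d .
\end{equation}
Call $P\in\calS_d$ \defi{rich} if it has positive level and at least half of
the primes in $(X,2X]$ occur as the degree of a child that is not a star.

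\begin{lem}\label{lem:few}
  The proportion of elements of $\calS_d$ that have positive level and at most
  $H$ children is $O(\varepsilon)$.
\end{lem}

\begin{proof}
  Use \eqref{eq:upper} with $S=\emptyset$ and $L\leq H$. Then $h_i\leq H$ and
  $U_i\leq h_id+\mu_iH$. By Proposition \ref{prop:small},
  \begin{equation*}
    \omega(\mu):=\sum_{h\leq H}w(\mu,h)(hd+\mu H)\ll H^3\mu^{-5/2}(d+\mu H).
  \end{equation*}
  Summing over the multiples $\mu$ of $p$ and using \eqref{eq:sizes}, we get
  $\sum_\mu\omega(\mu)\ll\varepsilon$. Write $M=d-\sum\mu_i$. By
  \eqref{eq:forest}, the proportion to be estimated is
  \begin{equation*}
    \ll\sum_{s\geq1}\frac1{s!}\sum_{\substack{\mu_1,\dots,\mu_s\\ M>0}}
    (d/M)^{3/2}\,\omega(\mu_1)\cdots\omega(\mu_s).
  \end{equation*}
  The terms with $M\geq d/2$ contribute $O(\varepsilon)$.

  In the other terms some $\mu_i$ exceeds $d/(2s)$, and then
  $d^{3/2}\omega(\mu_i)\ll s^{5/2}H^4$. As this $\mu_i$ varies, $M$ runs through
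  positive integers congruent to $d$ modulo $p$. By admissibility, the sum of
  $M^{-3/2}$ over these is $O(p^{-3/2}\log^3d)$. So these terms contribute
  \begin{equation*}
    \ll H^4p^{-3/2}\log^3d\,\sum_{s\geq1}\frac{s^{7/2}}{s!}
    \Bigl(\sum_\mu\omega(\mu)\Bigr)^{s-1}\ll\varepsilon,
  \end{equation*}
  again by \eqref{eq:sizes}.
\end{proof}

\begin{lem}\label{lem:many}
  The proportion of elements of $\calS_d$ that have more than $H$ children and
  are not rich is $O(\exp(-X))$.
\end{lem}

\begin{proof}
  Each such element is counted by \eqref{eq:upper}, with $L>H$, for some set
  $S$ consisting of at least half of the primes in $(X,2X]$. There are at most
  $4^X$ such sets. By the prime number theorem, each of them satisfies
  $\sum_mc_m^S\leq1-\eta$ for a common $\eta\asymp X^{-1/2}/\log d$. The
  innermost sum in \eqref{eq:upper} is therefore at most
  \begin{equation}\label{eq:split}
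    \exp(-\eta L)\leq\exp(-\eta H/4)\,\exp(-\eta L/4)
    \prod_{h_i>H}\exp\bigl(-\eta(h_i-1)/2\bigr).
  \end{equation}
  Note that $\eta H\gg X\log^2d$. Note also that $p^{-1/3}\log p=o(\eta)$,
  because $\theta/2<\alpha/3$.

  If $h_i\leq H$, then
  \begin{equation*}
    U_i\leq h_id\,(1+\mu_iL/d)\leq\frac{4h_id}{\eta}
    \exp\Bigl(\frac{\eta\mu_iL}{4d}\Bigr).
  \end{equation*}
  Since $\sum\mu_i\leq d$, the product of these exponentials is absorbed by the
  second factor in \eqref{eq:split}. What remains has total weight
  \begin{equation*}
    \Omega_1=\frac{4d}{\eta}\sum_\mu\sum_{h\leq H}h\,w(\mu,h)
    \ll\frac{\varepsilon}{\eta}\ll X^{1/2}\log d
  \end{equation*}
  by Proposition \ref{prop:small}.

  If $h_i>H$, then $U_i\leq p^{O(1+h_i/p)}$. By Proposition \ref{prop:large},
  these discs, taken together with the last factor in \eqref{eq:split}, have
  total weight
  \begin{equation*}
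    \Omega_2\leq\sum_{\mu\leq d}\ \sum_{H<h\leq d}p^{O(1)}
    \exp\bigl(O(hp^{-1/3}\log p)-\eta(h-1)/2\bigr)
    \leq p^{O(1)}\exp(-\eta H/3)\leq1 .
  \end{equation*}
  Summing over $s$ and over $S$, we bound the proportion by
  \begin{equation*}
    4^Xc_d^{-1}\exp(-\eta H/4+\Omega_1+\Omega_2)\ll\exp(-X).\qedhere
  \end{equation*}
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
  Embed $\Qbar$ in $K$ according to the given place. By Proposition
  \ref{prop:good} and Lemmas \ref{lem:few} and \ref{lem:many}, all but
  $O(\varepsilon C_d)$ elements of $\calS_d$ are rich. If $T$ is the tree of a
  rich polynomial, then Proposition \ref{prop:ram} and the prime number theorem
  give
  \begin{equation*}
    e(T)\geq\frac{\exp\bigl((1/2+o(1))X\bigr)}{d^3\log_pd}\geq\exp(d^\theta).
  \end{equation*}
  It remains to pass from polynomials to trees. There are at least $C_d/d$
  trees with $d$ edges, and one without nontrivial automorphisms comes from
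  exactly $d$ elements of $\calS_d$. A tree with a nontrivial automorphism is
  determined by its quotient, which has at most $d/2$ edges, together with the
  image of the fixed vertex. So there are $O(d^22^d)$ such trees, which is
  negligible. The proportion of trees with $e(T)<\exp(d^\theta)$ is therefore
  $O(\varepsilon)$.
\end{proof}

\begin{rmk}
  The exponent $4/27=\frac23\cdot\frac13\cdot\frac23$ has three sources.
  Proposition \ref{prop:good} needs $p$ to be below $d^{2/3}$. Lemma
  \ref{lem:few} then guarantees nearly $p^{1/3}$ children, and $H$ children
  realize most prime degrees up to about $H^{2/3}$. We do not expect the middle
  factor to be sharp, since the proof of Proposition \ref{prop:small} compares
  the polynomials having a wild disc with all of $\calS_D$.
\end{rmk}

\end{document}
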